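# Commuting transcendental entire functions have a common iterate up to translation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that two commuting transcendental entire functions $f,g$ satisfy $f^p=g^q+c$ for some $p,q\ge1$, where translation by $c$ commutes with both. This is the transcendental counterpart of Ritt's theorem on permutable rational functions. It implies that commuting nonlinear entire functions have the same Julia set, which answers a question of Baker.

## 1. Introduction

When do two holomorphic self-maps of a simply connected Riemann surface commute?

On the sphere, Julia [J] and Fatou [F] showed that commuting rational maps of degree at least two have the same Julia set. Ritt [R] showed that they have a common iterate, apart from the power, Chebyshev and Lattès families.

On the disc, the theory goes back to Cowen [C]. Contreras, Díaz-Madrigal and Gumenyuk [CDG1, CDG2] recently treated the parabolic case by simultaneous linearization. For zero hyperbolic step they embed the centralizer in $(\mathbb C,+)$ by a linearization coefficient, whose positive rational values give common iterates.

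On the plane, a nonlinear polynomial cannot commute with a transcendental function [B1, I]. For two transcendental functions, two problems have remained open.

*Baker's question* [B3]: *must the Julia sets coincide?* Bergweiler and Hinkkanen [BH] proved this when neither function has a fast escaping wandering domain. The best general result, by Benini, Rippon and Stallard [BRS], assumes only that neither has a simply connected one. See the recent surveys [BR, K].

*Classify the commuting pairs.* Baker [B2] showed that centralizers are countable. They have been determined for special families, and by Ng [Ng] for a generic class of left-prime functions. The general problem is described in [BRS] as seemingly out of reach.

We prove the analogue of Ritt's theorem with no additional hypothesis. Throughout, $f^n$ denotes the $n$-th iterate.

**Theorem A.** *Let $f$ and $g$ be commuting transcendental entire functions. There are integers $p,q\ge1$ and $c\in\mathbb C$ such that*
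$$f^p=g^q+c,\qquad f(z+c)=f(z)+c,\qquad g(z+c)=g(z)+c.$$
*In particular, if $f(z)-z$ is not periodic, then $f$ and $g$ have a common iterate.*

The pair $z+\sin z$, $z+\sin z+2\pi$ shows that $c$ is needed.

**Corollary B.** *Commuting nonlinear entire functions have the same Julia set.*

The analytic core is a Picard-type theorem.

**Theorem C.** *Let $H$ be a nonconstant entire function, and let $a_1,a_2,a_3$ be holomorphic in the unit disc $\mathbb D$ with $H\circ a_1=H\circ a_2=H\circ a_3$. Put $U=\log^+\max_j|a_j|$. Suppose that $(1-|t|)^NU(t)$ is unbounded for every $N$. Then two of the $a_j$ are algebraically dependent.*

The conclusion therefore holds for nonconstant entire $a_j$ as well: precompose with $\exp\exp\frac1{1-t}$.

Sections 2 and 3 prove Theorem C. They combine subharmonic limits with the auxiliary polynomial method of Siegel and Schneider. Sections 4 and 5 show that a function which commutes with $g$ and grows fast enough has $g$ as a right factor. Section 6 introduces an additive growth coefficient, which plays the role of the coefficient in [CDG1]. We prove that it is rational and deduce Theorem A.

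### Conventions

Write $D_r=D(0,r)$, and $M(r,\cdot)$ for the maximum modulus. The hull of a compact set is its union with its bounded complementary components. For entire $F$ we have $\operatorname{hull}F(\operatorname{hull}K)=\operatorname{hull}F(K)$. We use three elementary facts.

**Covering.** For entire $F$,
$$\operatorname{hull}F(\overline D_{20r})\supset\overline D\big(F(0),M(r,F-F(0))\big).\tag{1.1}$$
Indeed, a point outside the hull is omitted by a simply connected domain containing the hull, and Koebe's theorems apply by subordination.

**Circle principle.** Suppose $H$ is nonconstant and entire, $H\circ a=H\circ b$ on a set $E$, and $a(E)$ is a circle centred at $0$. Then $|b|\ge|a|$ somewhere on $E$, by the maximum principle.

**Factoring.** Let $A,B$ be nonconstant holomorphic maps from $\mathbb C$ to Riemann surfaces. If $B\circ\psi=B\circ\psi'$ for all pairs of local inverse branches of $A$, then $B=Q\circ A$ with $Q$ holomorphic on $A(\mathbb C)$.

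## 2. Symmetries close to the identity

A *symmetry* of a holomorphic function $G$ is a locally defined holomorphic map $\sigma$ with $G\circ\sigma=G$. Symmetries near the identity lie, to high accuracy, on one real flow.

**Lemma 2.1.** *For each $K\in\mathbb N$ there is $C_K$ with the following property. Let $\mathcal S$ be a family of symmetries of a nonconstant entire function, defined on $D(z_0,\varrho)$. Let $\sigma\in\mathcal S$ and $\mu=|\sigma(z_0)-z_0|>0$. Suppose that $|\tau-\mathrm{id}|\le2\mu$ for all $\tau\in\mathcal S$, and that $\Lambda=\varrho/\mu\ge C_K^2$.*

*Then there are a univalent function $\xi$ on $D(z_0,2\varrho/C_K)$ with $\frac12\le|\xi'|\le2$, and real numbers $s_\tau$ with $|s_\tau|\le3\mu$, such that*
$$|\xi\circ\tau-\xi-s_\tau|\le C_K\,\mu\,\Lambda^{-K}\quad\text{on }D(z_0,\varrho/C_K).$$

*Proof.* We start with an observation. Let $\eta$ be small and $|e|\le3$. Suppose a nonconstant holomorphic function on $D_{20}$ has symmetries $\sigma,\tau$ on $D_{15}$ within $\eta$ of $z+1$ and $z+e$. Then
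$$|\operatorname{Im}e|\le10\eta.\tag{2.1}$$
Otherwise take any point of the rectangle $|\operatorname{Re}z|\le1$, $|\operatorname{Im}z|\le4$. Apply whichever of $\tau^{\pm1}$ moves it towards the real axis. Then apply $\sigma^{\pm1}$ at most five times to bring the real part into $(-1,1)$. The result is an interior point with the same function value, contradicting the maximum principle.

Now normalize affinely so that $z_0=0$ and $\sigma(0)=1$. Suppose that, on a disc of radius comparable to $\Lambda$, the function $v=\sigma-\mathrm{id}$ is within $\eta$ of $1$ and each $\tau-\mathrm{id}$ is within $\eta$ of a constant. By Schwarz's lemma this holds initially with $\eta=10^{-3}$.

Introduce the coordinate $\xi=\int_0^z dz/v$ and put $e_\tau=\xi\circ\tau-\xi$. On a proportionally smaller disc, Cauchy's estimates give
$$e_\sigma=1+O(\eta/\Lambda),\qquad e_\tau'=O(\eta/\Lambda).$$
Applying (2.1) around each point, in the new coordinate, gives $\operatorname{Im}e_\tau=O(\eta/\Lambda)$. By the Borel–Carathéodory inequality, $e_\tau$ is within $O(\eta/\Lambda)$ of a real constant on a proportionally smaller disc. Repeat this step $K$ times. ∎

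**Corollary 2.2.** *Let $G$ be nonconstant and entire. Let $\Gamma$ be the group of its symmetries of the form $z+\sum_{k\ge1}c_ke^{-kz/q}$, with $q\in\mathbb N$, convergent in some right half-plane. There is $p>0$ such that every nontrivial $\sigma\in\Gamma$ satisfies*
$$\sigma(z)-z\sim c(\sigma)e^{-pz}\qquad(\operatorname{Re}z\to+\infty),$$
*with $c(\sigma)\neq0$. The ratios $c(\tau)/c(\sigma)$ are real, and $c(\sigma)$ determines $\sigma$.*

*Proof.* Let $\sigma-\mathrm{id}\sim ce^{-pz}$ and $\tau-\mathrm{id}\sim c'e^{-p'z}$, with the first asymptotically at least as large. Apply Lemma 2.1, with $K$ large, on a disc of small fixed radius centred at $x\to+\infty$. On a smaller disc of fixed radius we get
$$(c'/c)e^{(p-p')z}=(1+o(1))\,s_\tau/s_\sigma.$$
Hence $p=p'$ and $c'/c$ is real. If $c=c'$, then $\sigma^{-1}\tau-\mathrm{id}=o(e^{-pz})$, so $\sigma=\tau$. ∎

## 3. Proof of Theorem C

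Assume that the $a_j$ are pairwise algebraically independent.

### Step 1. Rescaling and two lower bounds

Let $N$ be a large absolute constant, chosen below. For $r<1$, let $t_r$ maximize $(r-|t|)^NU(t)$ on $\overline D_r$. Put $\delta=r-|t_r|$ and $T=U(t_r)$. Then $T\delta^N\to\infty$ as $r\to1$. By maximality and Cauchy's estimate,
$$\log|a_j(t)|\le T\Big(\frac{\delta}{r-|t|}\Big)^N,\qquad \log|a_j'(t)|\le CT\Big(\frac{\delta}{r-|t|}\Big)^N.\tag{3.1}$$
We use the coordinate $\zeta\in\mathbb D$ given by $t=t_r+\frac\delta2\frac{t_r}{|t_r|}\zeta$. Primes on the $a_j$ always mean $d/dt$. Note that $\log(1/\delta)=o(T)$.

We let $r\to1$ along a sequence, pass to subsequences freely, and suppress the index. The constants $c,C>0$ do not depend on the index. A quantity is *negligible* if it is $O(e^{-KT})$ for every $K$.

Let $\mathcal V_n$ be the finite-dimensional space of functions that are polynomials of degree at most $n$ in the $a_j,a_j'$. Call a sequence $W\in\mathcal V_n$ *normalized* if its norm is bounded above and below.

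**Claim 1.** *For normalized $W$, eventually*
$$\sup_{|\zeta|<1}\log|W|\le CnT,\qquad \max_{|\zeta|\le1/2}\log|W|\ge-CnT,$$
*with $C$ independent of $n$.*

The first bound follows from (3.1). For the second, take hyperbolic discs $B_0,B_1,\dots$ in $D_r$ of radius $1/10$, with centres spaced $1/10$ apart along the segment from $t_r$ to $0$. Put $K_k=-\log\sup_{B_k}|W|$. The three circles theorem and (3.1) give
$$K_{k+1}\ge\theta K_k-CnTe^{-Nk/10}$$
with an absolute $\theta\in(0,1)$.

Choose $N$ with $e^{-N/10}\le\theta/2$. If $K_0\ge2CnT/\theta$, induction gives $K_k\ge K_0e^{-Nk/10}$. For the disc nearest the origin, $K_k\ge cT\delta^N\to\infty$. This is impossible for normalized $W$. Since $B_0\subset\{|\zeta|\le1/2\}$, the claim follows.

**Claim 2.** *Fix a compact $\Delta\subset\mathbb D$ and $c>0$. Let $a$ be one of the $a_j$, and let $W\in\mathcal V_n$ be normalized. Suppose that, for every $w$ on some circle of radius $1$, the equation $a=w$ has at least $cT$ distinct solutions in $\Delta$ at which $\log|W|\le-\lambda T$. Then $\lambda\le Cn$, with $C$ independent of $n$.*

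Let $d$ be the pseudohyperbolic distance. By Claim 1 and the Poisson–Jensen formula, there are at most $CnT$ zeros $x_i$ of $W$ such that
$$\log|W(\zeta)|\ge\sum_i\log d(\zeta,x_i)-CnT\qquad(\zeta\in\Delta).$$
Take $\lceil cT\rceil$ of the solutions $\zeta_m$. Since $|a-w|\le e^{CT}$ on $\mathbb D$, Schwarz's lemma gives
$$\sum_m\log d(\zeta_m,x_i)\ge\log|a(x_i)-w|-CT.$$
Consequently
$$-\lambda T\lceil cT\rceil\ge\sum_i\log|a(x_i)-w|-CnT^2.$$
The mean of each logarithm over the circle is nonnegative, which proves the claim.

### Step 2. A point where the Wronskians are small

Put $W_{ij}=a_ia_j'-a_i'a_j$, which is not identically zero for $i\ne j$. Let $W$ be one of the $a_j$ or $W_{ij}$. By Claim 1 we may assume that $T^{-1}\log|W|$ converges in $L^1_{\rm loc}$, with its first derivatives, to a subharmonic function $w$ [Hö, §3.2].

Locally, $|\partial_\zeta^2\log W|\le CT+\sum|\zeta-x_i|^{-2}$, where the sum is over $O(T)$ zeros. Outside the discs $D(x_i,T^{-2/3})$, this sum has integral $O(T\log T)$. So it is at most $T^{3/2}$ off a set whose area tends to zero. Along a subsequence, for almost every $\zeta_0$,
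$$T^{-1}\log|W(\zeta_0)|\to w(\zeta_0),\qquad \frac{W(\zeta_0+s/T)}{W(\zeta_0)}\to e^{2\partial w(\zeta_0)s},\tag{3.2}$$
locally uniformly in $s\in\mathbb C$.

Call the limits $u_j$ and $w_{ij}$. The function $u=\max(0,u_1,u_2,u_3)$ is nonconstant, because $u(0)\ge1$ while $u<1$ near $-1/2$ by (3.1). After relabelling, the set
$$E=\{u_1=u>0,\ \nabla u_1\ne0\}$$
has positive area.

Near almost every $\zeta_0\in E$, the function $z=\log a_1$ is a coordinate ranging over discs whose radii tend to infinity. The circle principle excludes $u_j(\zeta_0)<u_1(\zeta_0)$. Thus $u_j=u_1$, and hence $\nabla u_j=\nabla u_1$, almost everywhere on $E$. For $j=2,3$ it follows that
$$\vartheta:=\frac{d\log(a_j/a_1)}{dz}=\frac{W_{1j}}{a_1'a_j}\to0.$$
In particular, $w_{1j}\le2u_1$ almost everywhere on $E$.

Suppose equality held on a set of positive area. At almost every point of that set the gradients would also agree. By (3.2), $\vartheta=\varepsilon(1+o(1))$ on $z$-discs of any fixed radius, where $0\ne\varepsilon\to0$. Therefore
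$$\log|a_j/a_1|=\text{const}+\operatorname{Re}(\varepsilon z)+o(|\varepsilon|).$$
The circle principle, applied to $a_1$ and to $a_j$, shows that this function has a zero in each subdisc of radius $10$. Two such subdiscs, $100$ apart in the direction $\bar\varepsilon$, give a contradiction.

We can therefore fix a density point $\zeta_0$ of $E$ such that
$$h:=u_1(\zeta_0)>0,\qquad w_{12}(\zeta_0)<2h,\qquad w_{13}(\zeta_0)<2h.$$

### Step 3. A long rectangle

By upper semicontinuity and Hartogs' lemma, there is a closed disc $\Delta\subset\mathbb D$ centred at $\zeta_0$ on which $|W_{1j}|\le e^{(2h-c)T}$. Since $u_1$ is not locally constant at $\zeta_0$, we can choose
$$h<h_1<h_2<\sup_{\operatorname{int}(\frac14\Delta)}u_1.$$
Let $\tilde a$ be a Taylor polynomial of $a_1$ in $\zeta$, of degree at most $CT$, with $|a_1-\tilde a|\le1$ on $\Delta$. Then $\log|\tilde a|<h_1T$ on a fixed small disc $\Delta'$ about $\zeta_0$, and $\log|\tilde a|>h_2T$ somewhere in $\frac14\Delta$.

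Take a regular value $x\in(h_1T,h_2T)$ of $\log|\tilde a|$. The component of $\{\log|\tilde a|<x\}$ containing $\Delta'$ is bounded by a Jordan curve that meets $\frac14\Delta$. This curve contains an arc $\gamma_x\subset\frac12\Delta$ of length at least $c$.

By the coarea formula,
$$\int dx\int_{\Delta\cap\{\log|\tilde a|=x\}}\frac{|d\zeta|}{|\partial_\zeta\log\tilde a|}\le\pi.$$
So the inner integral is at most $C/T$ for half of these $x$. For such $x$, Cauchy–Schwarz shows that $\arg\tilde a$ increases by at least $cT$ along $\gamma_x$. As $\tilde a$ has $O(T)$ critical values, we may also take $x$ at distance at least $c$ from their log-moduli and from $h_1T$.

The inverse $\zeta(z)$ of $\log\tilde a$ along $\gamma_x$ then continues to the strip $|\operatorname{Re}z-x|<c$ and omits $\Delta'$. Apply Cauchy's estimate to the bounded function $1/(\zeta(z)-\zeta_0)$. We obtain a rectangle of fixed width and height $cT$ on which $\zeta(z)$ is injective, takes values in $\Delta$, and has bounded derivative.

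On this rectangle,
$$\frac{d}{dz}\frac{a_j}{a_1}=\frac{W_{1j}}{a_1^2}\frac{dt}{dz}=O(e^{-cT}).$$
Together with the circle principle, this gives
$$\log a_j=z+\theta_j+O(e^{-cT}),\qquad\theta_1=0,\quad\theta_j=O(1),\quad\operatorname{Re}\theta_j\to0.\tag{3.3}$$

### Step 4. Auxiliary polynomials

Fix $i<j$ and write $(a,b)=(a_i,a_j)$ and $\theta=\theta_j-\theta_i$. Shrink the rectangle and use $z=\log a$ as its coordinate. Then $\operatorname{Re}z\ge cT$ and
$$\log b=\varphi(z)=z+\theta+O(e^{-cT}).$$
On a disc of fixed radius, consider the maps
$$\varphi_m(z)=\varphi(z+2\pi im)-2\pi im,\qquad0\le m\le cT.$$
They are symmetries of $G=H\circ\exp$, and so are the maps $\sigma_m=\varphi_0^{-1}\varphi_m=\mathrm{id}+O(e^{-cT})$.

We claim that there are a point $z_0$, a univalent $\xi$ with $\frac12\le|\xi'|\le2$, and numbers $s_m=O(e^{-cT})$ such that
$$\varphi_m(z)=\Phi(z,s_m)+\text{negligible},\qquad\Phi(z,s):=\varphi_0\big(\xi^{-1}(\xi(z)+s)\big).\tag{3.4}$$
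Here $\Phi$ is holomorphic for $|z-z_0|,|s|<2T^{-4}$, and the error is uniform in $z$ and $m$.

To see this, put $\mu(z)=\max_m|\sigma_m(z)-z|$. If $\mu$ is negligible on the half-size disc along a subsequence, take $\xi=\mathrm{id}$ and $s_m=0$. Otherwise start at a point where $\mu\ge e^{-CT}$. Whenever possible, move by at most $T^{-2}$ to a point where $\mu$ is more than twice as large. This stops after $O(T)$ moves, at a point $z_0$. Apply Lemma 2.1 on $D(z_0,T^{-2})$, letting $K\to\infty$ so slowly that $C_K\le T$. This proves (3.4).

Put $\omega=ab'/(a'b)$. On the rectangle, $\omega=\varphi'$.

**Claim 3.** *(i) No fixed positive proportion of the $\varphi_m$ can be negligibly close to one another on $D(z_0,T^{-4})$, even along a subsequence.*

*(ii) The functions $a,b,\omega$ are algebraically dependent.*

Suppose (i) fails, and let $\varphi_*$ be one of those maps. By linear algebra there is a polynomial $P$, of degree at most $n$ in each variable and with coefficient norm $1$, such that $P(e^z,e^{\varphi_*(z)})$ vanishes to order $L=n^2$ at $z_0$. Since $a,b$ are independent, $W=P(a,b)\in\mathcal V_{2n}$ is normalized.

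The circle $|w-e^{z_0}|=1$ corresponds to $|z-z_0|\le e^{-cT}$. There, on each of the sheets in question, Schwarz's lemma gives
$$\log|W|\le CnT-cLT,\tag{3.5}$$
with $c,C$ independent of $n$. For large $n$ this contradicts Claim 2.

Suppose (ii) fails. Choose $P$ in the same way, now in three variables, so that $P(e^z,e^\Phi,\Phi_z)$ vanishes to total order $L=\lfloor n^{3/2}\rfloor$ at $(z_0,0)$. This imposes fewer than $(n+1)^3$ linear conditions. The function $W=(a'b)^nP(a,b,\omega)\in\mathcal V_{4n}$ is normalized. Since $s_m=O(e^{-cT})$, estimate (3.5) holds on all the sheets. This again contradicts Claim 2.

### Step 5. Separation of variables

By Claim 3(ii), there is a fixed irreducible polynomial $P$ with $P(a,b,\omega)\equiv0$. It involves its last variable and is not a multiple of that variable.

The function $R(z,s)=P(e^z,e^\Phi,\Phi_z)$ is $O(e^{CT})$, and is negligible at each $s=s_m$. By Claim 3(i), for every fixed $L$ we can successively choose $L$ of the $s_m$ with mutual distances at least $e^{-C_LT}$. The Lagrange interpolant of $R(z,\cdot)$ at these points is negligible. Subtracting it and applying Schwarz's lemma gives $|R|\le e^{CT-cLT}$ for $|s|\le e^{-cT}$. As $L$ is arbitrary, $R$ is negligible there.

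By (3.4),
$$\Phi_z=\frac{\xi'(z)}{(\xi\circ\varphi_0^{-1})'(\Phi)}.$$
In the coordinates $x=e^z$, $y=e^\Phi$, we conclude that $P(x,y,X(x)Y(y))$ is negligible on a bidisc of radius at least $e^{-CT}$, for some bounded holomorphic $X,Y$.

Eliminate the $\omega_{kl}$ by successive resultants from
$$\omega_{11}\omega_{22}-\omega_{12}\omega_{21}\quad\text{and}\quad P(x_k,y_l,\omega_{kl}),\qquad k,l\in\{1,2\}.$$
The result is a fixed polynomial $Q(x_1,x_2,y_1,y_2)$ in the ideal that they generate. Substituting $\omega_{kl}=X(x_k)Y(y_l)$ shows that $Q$ is negligible on a polydisc of radius at least $e^{-CT}$. By Cauchy's estimates, all its derivatives are negligible at the centre. A nonzero polynomial has a nonzero constant derivative, so $Q=0$.

Hence four branches of the algebraic function defined by $P=0$ satisfy $\omega_{11}\omega_{22}=\omega_{12}\omega_{21}$ identically. Fixing $x_2,y_2$, we see that one branch has the form $\alpha(x)/\beta(y)$, with $\alpha,\beta$ nonzero algebraic functions. By irreducibility, every branch has this form for suitable branches of $\alpha,\beta$.

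Thus on our rectangle we have the exact equation
$$B'(\varphi(z))\,\varphi'(z)=A'(z),\tag{3.6}$$
where $A'(z)=\alpha(e^z)$ and $B'(z)=\beta(e^z)$ on a right half-plane. Both are Laurent series in $e^{-z/q}$ with finite principal part, for some $q$. Along a subsequence they do not depend on the index.

### Step 6. The contradiction

The primitives satisfy $A(z+2\pi iq)=A(z)+A_0$ and $B(z+2\pi iq)=B(z)+B_0$. Put $\lambda=A_0-B_0$. Integrating (3.6) gives
$$B\circ\varphi_{m+q}=B\circ\varphi_m+\lambda.$$
Far to the right $B''/B'$ is bounded, so $B$ is injective on discs of a small fixed radius. If $\lambda=0$, then $\varphi_{m+q}=\varphi_m$, contrary to Claim 3(i). Hence $\lambda\ne0$.

The symmetries $\sigma=\varphi_0^{-1}\varphi_q$ and $\tau=\varphi_q\varphi_0^{-1}$ are $o(1)$-close to the identity and satisfy
$$A\circ\sigma=A+\lambda,\qquad B\circ\tau=B+\lambda.$$
This forces $A',B'\to\infty$ as $\operatorname{Re}z\to+\infty$. By the implicit function theorem in the variable $e^{-z/q}$, the maps $\sigma,\tau$ extend to elements of the group $\Gamma$ of Corollary 2.2, with
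$$\sigma-\mathrm{id}\sim\lambda/A',\qquad\tau-\mathrm{id}\sim\lambda/B'.$$
So $A'$ and $B'$ are asymptotic to multiples of $e^{pz}$, where $p$ depends only on $H$, and $A'/B'$ tends to a real number $\nu$. By (3.6), $\nu e^{-p\theta}\to1$. Since $\operatorname{Re}\theta\to0$, we have $\nu=\pm1$.

If $\nu=1$, Corollary 2.2 gives $\sigma=\tau$, so $(A-B)\circ\sigma=A-B$. Comparing leading terms gives $A'=B'$, and hence $\lambda=0$. This has been excluded.

Therefore $e^{p(\theta_j-\theta_i)}\to-1$ for each of the three pairs $i<j$. This is impossible, since $\theta_3-\theta_1=(\theta_3-\theta_2)+(\theta_2-\theta_1)$. Theorem C is proved. ∎

## 4. Algebraic curves in the fibres of an entire function

Call an irreducible algebraic curve in $\mathbb C^k$ *admissible* if $H(x_1)=\dots=H(x_k)$ on it for some nonconstant entire $H$. Denote by $\pi_j$ the coordinate functions on its normalization.

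**Lemma 4.1.** *At every puncture of the normalization of an admissible curve, the $\pi_j$ have poles of a common order $q\le2$.*

*Proof.* Some coordinate has a pole. By the circle principle, all have poles of the same order $q$.

As a function of $z=\log\pi_1$, the map $\varphi=\log\pi_j$ equals $z$ plus a convergent series in $e^{-z/q}$. Put $\varphi_m(z)=\varphi(z+2\pi im)-2\pi im$. Then $\sigma_m=\varphi^{-1}\varphi_m$ belongs to the group $\Gamma$ of $H\circ\exp$.

Suppose the series has a first term $\gamma e^{-pz}$ with $p\notin\mathbb Z$, and put $\epsilon=e^{-2\pi ip}$. Then
$$\sigma_m-\mathrm{id}=\gamma(\epsilon^m-1)e^{-pz}+o(e^{-pz}).$$
If $\sigma_2\ne\mathrm{id}$, Corollary 2.2 makes $\epsilon+1$ real and nonzero. This is impossible because $|\epsilon|=1$ and $\epsilon\neq1$. So every $\pi_j$ is a single-valued function of $\sqrt{\pi_1}$ near the puncture. The normalization map is generically injective, so $q\le2$. ∎

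Let $g$ be transcendental entire, acting coordinatewise on $\mathbb C^k$.

**Lemma 4.2.** *There is a finite set $\mathcal T(g)$, consisting of polynomials of degree at most $2$ on $\mathbb C$ and Laurent polynomials of degree at most $4$ on $\mathbb C^*$, with the following property. If $g$ maps an irreducible algebraic curve into an admissible curve $V$, then each coordinate on the normalization of $V$ has the form $\Theta\circ\alpha$, with $\Theta\in\mathcal T(g)$ and $\alpha$ an isomorphism.*

*Proof.* The source curve is also admissible. Lift $g$ to a map $\gamma:\Sigma\to\Sigma'$ of normalizations. Corresponding coordinates satisfy $\pi'\circ\gamma=g\circ\pi$, so $\gamma$ has essential singularities at the punctures. By Picard's theorem, $\Sigma'$ is $\mathbb C$ or $\mathbb C^*$. Lemma 4.1 bounds $d'=\deg\pi'$ by $2$ or $4$, respectively.

Put $d=\deg\pi$, and use Nevanlinna functions on $\Sigma$ for the exhaustion $|\pi|\le r$. Then $d'T(r,\gamma)=dT(r,g)+O(\log r)$. If $e$ is a critical value of $\pi'$, the first main theorem gives
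$$d\,\overline N(r,e,g)\le\sum_{\pi'(x)=e}N(r,x,\gamma)+O(\log r)\le(d'-1)T(r,\gamma)+O(\log r).$$
Thus $\overline N(r,e,g)\le(\frac34+o(1))T(r,g)$. By the second main theorem, only finitely many values $e$ satisfy this inequality. Up to isomorphism, there are finitely many coverings of degree at most $4$ branched over a given finite set. ∎

The next lemma fails for $g(z)=z^2$. It is the reason why Theorem A has no analogue of the power and Chebyshev families.

**Lemma 4.3.** *There are integers $h,k$, depending only on $g$, with the following property. Let $a_1,\dots,a_k$ be nonconstant holomorphic functions on a disc such that $g^m\circ a_1=\dots=g^m\circ a_k$ for some $m$. Suppose that, for each $0\le l\le h$, the functions $g^l\circ a_j$ are pairwise algebraically dependent. Then two of the functions $g^h\circ a_j$ coincide.*

*Proof.* Take $h=|\mathcal T(g)|+1$, and suppose the $g^h\circ a_j$ are distinct. We bound $k$.

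The tuples $(g^l\circ a_j)_j$ lie on admissible curves. Let $\Sigma_l$ be their normalizations, with coordinates $\pi_{l,j}$. For each $j$, Lemma 4.2 gives $1\le l<l'\le h$ and $\Theta\in\mathcal T(g)$ such that
$$\pi_{l,j}=\Theta\circ\alpha_j,\qquad\pi_{l',j}=\Theta\circ\beta_j.$$
Let $\gamma:\Sigma_l\to\Sigma_{l'}$ lift $g^{l'-l}$. The map $\tilde g=\beta_j\gamma\alpha_j^{-1}$ satisfies $\Theta\circ\tilde g=g^{l'-l}\circ\Theta$. This equation has at most four solutions $\tilde g$. So the data $(l,l',\Theta,\tilde g)$ range over a finite set depending only on $g$. It suffices to bound the number of indices with the same data.

Let $1$ be one such index, and put $A_j=\alpha_j\alpha_1^{-1}$ and $B_j=\beta_j\beta_1^{-1}$. The $B_j$ are distinct. Both $A_j$ and $B_j$ lie in the group $\mathcal G_m$ of automorphisms preserving $g^m\circ\Theta$. The pairs $(A_j,B_j)$ belong to the group of solutions of
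$$\tilde g\circ A=B\circ\tilde g.\tag{4.1}$$

Since $\tilde g$ is not a monomial, comparison of Laurent coefficients shows that only finitely many pairs $(\lambda,\mu)\in(\mathbb C^*)^2$ satisfy $\tilde g(\lambda z)=\mu\tilde g(z)$. On $\mathbb C^*$ these form a subgroup of index at most four among the solutions of (4.1), which gives the bound.

The same argument works on $\mathbb C$ if the increasing union $\bigcup_m\mathcal G_m$ contains no nontrivial translation, since that group then has a common fixed point.

In the remaining case, increase $m$ so that $\mathcal G_m$ contains a nontrivial translation. Its translations form a cyclic group $\langle t\rangle$ of index at most two. Three indices would give a solution of (4.1) in $\mathcal G_m$ with $B=t^b$, $b\ne0$. Then $A$ has infinite order, so $A=t^a$, and
$$\tilde g^{\,n}\circ t^{a^n}=t^{b^n}\circ\tilde g^{\,n}.$$
For $n\ge m$, the function $\Theta\circ\tilde g^{\,n}=g^{n(l'-l)}\circ\Theta$ is $t$-invariant. Hence the polynomial $\Theta$ is periodic, which is absurd. ∎

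## 5. The division theorem

Fix a transcendental entire $g$, and let $\mathcal Z$ be the set of nonconstant entire functions commuting with it. We measure their growth against iterates of $g$, following an idea of Baker [B1].

By (1.1), choose $R_0$ with $\operatorname{hull}g(\overline D_{R_0})\supset\overline D_{1000R_0}$. Put
$$K_j=\operatorname{hull}g^j(\overline D_{R_0}),\qquad\rho_j=\max_{K_j}|z|.$$
The sets $K_j$ increase. With $\mu=M(R_0,g^j-g^j(0))$, we have $|g^j(0)|\le\mu$ and $\rho_j\le2\mu$. By (1.1) and Schwarz's lemma, $K_{j+1}\supset\overline D(g^j(0),50\mu)$. Hence
$$K_j\subset\overline D_{\rho_j}\subset\overline D_{20\rho_j}\subset K_{j+1},\qquad\frac{\log\rho_{j+2}}{\log\rho_j}\to\infty.\tag{5.1}$$
The limit follows from $\rho_{j+2}\ge M(\rho_j,g)$.

Call $F\in\mathcal Z$ *$n$-large* if $\operatorname{hull}F(K_j)\supset K_{j+n}$ for some $j$, and *$n$-small* if $F(K_j)\subset K_{j+n}$ for some $j$. By commutativity, either inclusion then holds for all larger $j$. Every $F\in\mathcal Z$ is $n$-small for some $n$.

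**Proposition 5.1.** *Let $G=g^m$. There is $n$ such that, for every $n$-large $F\in\mathcal Z$ and any three branches $\psi_1,\psi_2,\psi_3$ of $G^{-1}$ on a disc, two of the functions $F\circ\psi_i$ are algebraically dependent.*

*Proof.* **Case 1: some transcendental $F_0\in\mathcal Z$ has bounded minimum modulus.**

By the Wiman–Heins theorem [Ha, Ch. 6], $\log M(r,F_0)\ge c\sqrt r$ for all large $r$. Since $F_0$ is $n_0$-small for some $n_0$, there is $\ell$ such that
$$\log\log\rho_{j+\ell}\ge\rho_j\quad\text{for all large }j.\tag{5.2}$$
Take $n=2m+7+\ell$.

Let $S$ be the Riemann surface obtained by simultaneous unbranched continuation of the $\psi_i$ from the centre $w_0$ of the disc. On $S$ the functions $a_i=F\circ\psi_i$ all satisfy $G\circ a_i=F(w)$. If the universal cover of $S$ is $\mathbb C$, the entire case of Theorem C applies. Assume that $S$ is hyperbolic. We verify the growth hypothesis on its universal cover.

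For large $j$, put $\rho=\rho_{j+2}$. Consider the two families of spirals
$$w=w_0+e^{(1\pm i)s+i\theta},\qquad s_0\le s\le s_1:=\log(2\rho_j)+2\pi,$$
where $s_0$ is fixed so that they start inside the disc. Continue the $\psi_i$ along each spiral as long as all $|\psi_i|<\rho$. Discard the finitely many spirals through critical values of $G|_{\overline D_\rho}$.

On the region swept out in either family, each $\psi_i$ is injective. Thus
$$\iint\frac{|\psi_i'|^2}{(1+|\psi_i|)^2}\,dA\le C\log\rho,\qquad\iint|\psi_i'|^2\,dA\le\pi\rho^2.\tag{5.3}$$
By the first bound and Cauchy–Schwarz, the set of $\theta$ for which some $|\psi_i|$ reaches $\rho$ has measure $O(s_1/\log\rho)=o(1)$.

An inverse branch of $G$ through $x\in D_\rho$ extends to a disc of radius $c|G'(x)|^2/M(2\rho,G)$. So along our lifts, the hyperbolic metric of $S$ is at most
$$CM(2\rho,G)\sum_i|\psi_i'|^2\,|dw|.$$
By the second bound in (5.3), each family contains a spiral that lifts completely and stays within hyperbolic distance $d_j:=CM(2\rho,G)\rho^2$ of the base point. By (5.1), $d_j^2\le\rho_{j+m+5}$ for large $j$.

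Since $F$ is $n$-large, the set $\{|F|>\rho_{j+n-1}\}$ has an unbounded component meeting $\overline D_{\rho_j}$. It contains an arc crossing the annulus $s_1-2\pi\le\log|w-w_0|\le s_1$. On this arc, one of the functions $\arg(w-w_0)\mp\log|w-w_0|$ varies by at least $2\pi$. So the arc meets every spiral of one family.

At the corresponding point of the good lift, $G(a_1)\notin K_{j+n-1}$. Hence $|a_1|>\rho_{j+n-m-2}$, and (5.2) gives $\log\log|a_1|\ge d_j^2$. On the universal cover, this happens at a point $t$ with $1-|t|\ge e^{-d_j}$. Theorem C applies.

**Case 2: every transcendental member of $\mathcal Z$ has unbounded minimum modulus.**

Take $n=m+3$. We use Ritt's decomposition theorem in the following form [ZM, §2]. If nonconstant polynomials satisfy $A\circ B=C\circ D$, then
$$A=V\circ A_1,\qquad C=V\circ C_1,\qquad A_1\circ B=C_1\circ D,$$
where, up to affine maps on both sides, either $A_1$ is a power or a Chebyshev polynomial, or $C_1$ is a power. Degree one is allowed.

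Let $R$ be large and not the modulus of a critical value of $F\circ G$. The component $X_R$ of $(F\circ G)^{-1}(D_R)$ containing $0$ is a bounded Jordan domain. So are $Y_R=F(X_R)$ and $Z_R=G(X_R)$, and each of the three families exhausts $\mathbb C$. We have a commutative square of proper maps
$$X_R\xrightarrow{F}Y_R\xrightarrow{G}D_R,\qquad X_R\xrightarrow{G}Z_R\xrightarrow{F}D_R.$$
Near the boundaries, suitable roots of the maps to $D_R$ are coordinates in which all four maps are monomials. Glue the exterior of a disc to each domain using these coordinates. This turns the square into a square of polynomials.

For a power or Chebyshev polynomial $A_1$, the curve $A_1(y)=A_1(y')$ is a union of lines and conics. Ritt's theorem therefore gives one of two alternatives.

1. For any branches $\psi,\psi'$ of $G^{-1}$ with values in $X_R$, the pair $(F\psi,F\psi')$ lies on an irreducible analytic curve in $Y_R\times Y_R$ whose projections are proper of degree at most two.
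2. For any branches $\psi,\psi'$ of $F^{-1}$ with values in $X_R$, the pair $(G\psi,G\psi')$ lies on the graph of an automorphism of $Z_R$.

Suppose (1) holds for arbitrarily large $R$. The curves containing the germ $(F\psi_1,F\psi_2)$ increase with $R$, and their degrees stabilize. Their union is an analytic curve in $\mathbb C^2$ with proper projections. For each $b\in\mathbb C$, the product of $y'-b$ over the points $(y,y')$ of this curve is entire in $y$ and tends to infinity. It is therefore a polynomial. So the curve is algebraic, as required.

Otherwise (2) holds for all large $R$ under consideration. The automorphisms then extend to affine maps that preserve $F$ and all large $Z_R$. The group they generate contains no nontrivial translation and preserves $F$. It is thus a finite rotation group, say of order $d$ about a point $b$.

By factoring, $(G-b)^d=Q\circ F$, where the exponent denotes an ordinary power. The nonconstant function $Q$ is entire, since $F(\mathbb C)=\bigcup Y_R=\mathbb C$. For large $j$ this gives
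$$M(\rho_{j+m+2},Q)\le(\rho_{j+m}+|b|)^d,$$
contrary to (5.1). ∎

**Theorem 5.2 (division).** *There is $n_g$ such that every $n_g$-large $F\in\mathcal Z$ has the form $F=r\circ g$ with $r\in\mathcal Z$.*

*Proof.* Take $h,k$ from Lemma 4.3 and $m$ with $2^m\ge2^{h+1}k$. Let $n_g$ be given by Proposition 5.1 for $G=g^{m+h}$.

Suppose that two branches of $g^{-1}$ have different compositions with $F$. By Gross's star theorem [Ne], inverse branches of an entire function continue along almost every ray. So every disc contains a subdisc carrying two such branches.

By induction, some disc carries $2^m$ branches of $g^{-m}$ whose compositions with $F$ are pairwise distinct. Indeed, commutativity ensures that distinct compositions remain distinct after a further pullback by $g$.

Pull each branch back by a branch of $g^{-h}$, shrinking the disc if necessary. We get branches $\psi_j$ of $G^{-1}$ such that the functions $a_j=F\circ\psi_j$ satisfy $G\circ a_j=F$, while the $g^h\circ a_j$ are distinct.

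For $0\le l\le h$, the function $g^l\circ F$ is $n_g$-large. By Proposition 5.1, algebraic dependence divides the functions $g^l\circ a_j$ into at most two classes. So some $k$ indices lie in a single class for every $l$. This contradicts Lemma 4.3.

By factoring, $F=r\circ g$ with $r$ holomorphic on $g(\mathbb C)$. Commutativity gives $g\circ r=F$. Thus $g\circ r$ is bounded near a possible omitted value of $g$, and the singularity of $r$ there is removable. ∎

## 6. Proof of Theorem A

### The growth coefficient

For $F\in\mathcal Z$, let $\ell^+(F)$ be the least $n$ such that $F$ is $n$-small. It exists by (5.1) and Liouville's theorem. Let $\ell^-(F)$ be the greatest $n$ such that $F$ is $n$-large. Then
$$\ell^+(F)-3\le\ell^-(F)\le\ell^+(F).$$
For the first inequality, put $n=\ell^+(F)$. For large $j$ we have $F(K_j)\not\subset K_{j+n-1}$, so $M(\rho_j,F)>20\rho_{j+n-2}$. Now (1.1) gives $\operatorname{hull}F(K_{j+1})\supset K_{j+n-2}$.

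Under composition, $\ell^+$ is subadditive and $\ell^-$ is superadditive. Hence
$$\chi(F)=\lim_{n\to\infty}\ell^+(F^n)/n$$
exists, lies in $[\ell^-(F),\ell^+(F)]$, and is additive on commuting pairs. Also $\chi(g)=1$. By Theorem 5.2, $g$ is a right factor of $F$ whenever $\chi(F)\ge C_0:=n_g+3$.

Now let $f\in\mathcal Z$ be transcendental. The hulls of the images of a large disc under its iterates exhaust the plane. So high iterates of $f$ are $n$-large for any given $n$, and $\chi(f)>0$. Exchanging the roles of $f$ and $g$, Theorem 5.2 gives $g^n=f_*\circ f$ for some $n$ and some entire $f_*$. By cancellation, $f_*$ commutes with both $f$ and $g$.

For $v=(i,j)\in\mathbb Z^2$, put $\chi(v)=i\chi(f)+j$. Whenever $\chi(v)\ge C_0$, there is a unique entire function $r_v$ such that
$$r_v\circ f^a\circ g^b=f^{i+a}\circ g^{j+b}\quad\text{for all large }a,b.$$
To construct it, start from $f^i\circ g^J$ if $i\ge0$, or $f_*^{-i}\circ g^J$ if $i<0$, with $J$ large. Then divide repeatedly by $g$. These functions satisfy $r_v\circ r_w=r_{v+w}$.

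### A quotient on which a half-plane of $\mathbb Z^2$ acts

We use a quotient by an analytic equivalence relation, as in [ER, Ng]. For nonconstant holomorphic $\varphi,\psi$ on a disc, put
$$\kappa(\varphi,\psi)=\sup\{\chi(v):\chi(v)\ge C_0,\ r_v\circ\varphi\ne r_v\circ\psi\},$$
with $\sup\emptyset=-\infty$.

Fix $y>C_0$. There is a holomorphic surjection $u:\mathbb C\to\Sigma$, where $\Sigma$ is $\mathbb C$ or $\mathbb C^*$, such that
$$u\circ\varphi=u\circ\psi\iff\kappa(\varphi,\psi)<y.\tag{6.1}$$

To see this, take an integer $n\ge y$. Let $\mathcal R$ be the union of those irreducible components of $\{g^n(x)=g^n(x')\}$ on which $\kappa<y$. Since $\kappa$ satisfies the ultrametric inequality and is invariant under reparametrization, $\mathcal R$ is an equivalence relation. It is closed and has open projections, so the quotient is Hausdorff.

Locally, $\mathcal R$ is the orbit relation of a subgroup of the finite cyclic group of local symmetries of $g^n$. This gives charts on the quotient. The quotient is an image of $\mathbb C$ and carries a nonconstant holomorphic function. It is therefore $\mathbb C$ or $\mathbb C^*$.

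For $\chi(v)\ge y$, factoring gives $r_v=P_v\circ u$ with $P_v$ holomorphic on $\Sigma$. Fix $e\in\mathbb Z^2$ with $\chi(e)\ge C_0$. By (6.1),
$$u\circ r_e\circ\varphi=u\circ r_e\circ\psi\iff\kappa(\varphi,\psi)<y+\chi(e).\tag{6.2}$$
The same holds with $e+w$ in place of $e$ whenever $\chi(w)\ge0$. So for each such $w$ there is a holomorphic map $\tau_w$ with
$$\tau_w\circ u\circ r_e=u\circ r_{e+w}.$$
By Picard's theorem it is defined on all of $\Sigma$, except possibly at one point when $\Sigma=\mathbb C$. The identity $P_v\circ\tau_w=P_{v+w}$ shows that this singularity is removable. Cancellation of nonconstant right factors now gives
$$\tau_0=\mathrm{id},\qquad\tau_w\circ\tau_{w'}=\tau_{w+w'},$$
and, for $\chi(v)\ge y$,
$$\tau_v=u\circ P_v,\qquad r_{v+w}=P_v\circ\tau_w\circ u.\tag{6.3}$$

### The coefficient $\chi(f)$ is rational

Suppose not. Take $n>C_0+\chi(e)$ and a pair $\varphi,\psi$ identified by $g^{n+1}$ but not by $g^n$. Then $n\le\kappa(\varphi,\psi)\le n+1+C_0$. Carry out the construction with $y=\kappa(\varphi,\psi)-\chi(e)$. By (6.2), there are two distinct points of $\Sigma$ that are identified by every $\tau_w$ with $\chi(w)>0$.

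We may assume that these maps act on $\mathbb C$. Indeed, suppose $\Sigma=\mathbb C^*$. By (6.3), an iterate of each $\tau_w$ factors through $\mathbb C$, so $\tau_w$ has a logarithm $L_w$. Fix one of them, $L_{w_0}$, and normalize the others by $L_w\circ\tau_{w_0}=L_{w_0}\circ\tau_w$. Then $L_w\circ\tau_{w'}=L_{w+w'}$. The entire functions $L_w\circ\exp$ obey the same composition law, and all identify $0$ and $2\pi i$.

After an affine conjugacy, we thus have nonconstant entire functions $\tau_w$, for $\chi(w)>0$, with $\tau_w(0)=\tau_w(1)$. Call such a function $\tau$ *$R$-covering* if $\operatorname{hull}\tau(\overline D_R)\supset\overline D_1$. If $\tau$ is $R$-covering and $R\ge10^8$, then
$$\operatorname{hull}\tau(\overline D_\rho)\supset\overline D_{M(R,\tau)\rho^{3/2}}\qquad(\rho\ge R^5).\tag{6.4}$$
To prove this, put $\mu=M(R,\tau-\tau(0))$. Then $|\tau(0)|\le\mu$ and $1\le M(R,\tau)\le2\mu$. The maximum principle for $(\tau(z)-\tau(0))/(z(z-1))$ gives
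$$M(\rho/20,\tau-\tau(0))\ge\frac{\mu\rho^2}{1600R^2},$$
and (1.1) gives (6.4).

Run the subtractive Euclidean algorithm from the pair $(1,0),(0,1)$. At stage $k$, order the pair as $v_k,w_k$ with $\chi(v_k)>\chi(w_k)>0$, and replace it by $v_k-w_k,\ w_k$. By irrationality this never stops.

Choose $R_1\ge10^8$ so that $\tau_{v_1}$ and $\tau_{w_1}$ are $R_1$-covering, and put
$$R_{k+1}=2R_k\,M(R_k,\tau_{w_k}).$$
Since $\tau_{v_k}=\tau_{v_k-w_k}\circ\tau_{w_k}$, induction shows that both maps at stage $k$ are $R_k$-covering. In particular $R_k\to\infty$. As $(3/2)^4>5$, five applications of (6.4) give
$$\operatorname{hull}\tau_{5w_k}(\overline D_{R_k^5})\supset\overline D_{R_{k+1}^5}.$$

But $(1,1)=w_1+\dots+w_{k-1}+v_k+w_k$ for every $k$. These inclusions and (6.4) show that the fixed compact set $\operatorname{hull}\tau_{(5,5)}(\overline D_{R_1^5})$ contains $\overline D_{R_k^5}$ for every $k$. This is a contradiction.

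### Conclusion

Choose $w=(p,-q)$ with $p,q\ge1$ and $\chi(w)=0$. Carry out the construction with any $y>C_0$. Then $t=\tau_w$ is an automorphism of $\Sigma$, with inverse $\tau_{-w}$. Take $v=(0,n)$ with $n\ge y$, and write $P=P_v$ and $G=g^n=P\circ u$. We claim that
$$P\circ t^k=P+c\quad\text{for some }k\ge1\text{ and }c\in\mathbb C.\tag{6.5}$$

This is clear if $t$ has finite order, so suppose it has infinite order. It commutes with $\tau_v=u\circ P$, which is not an automorphism because $G$ is not injective. If $\lambda$ is not a root of unity, only linear maps commute with $z\mapsto\lambda z$. Hence $\Sigma=\mathbb C$ and, after scaling, $t(z)=z+1$.

The entire functions $a_j(z)=P(z+j)$ satisfy
$$u\circ a_j=\tau_v+j,\qquad G\circ a_j=a_j\circ\tau_v.$$
Apply Theorem C with $H=e^{2\pi iu}$. The $a_j$ fall into at most two classes under algebraic dependence. Choose more than $|\mathcal T(G)|$ of them from one class. They lie on an admissible curve that $G$ maps into itself.

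By Lemma 4.2, two of its coordinates, with indices $i<j$, have the form $\Theta\circ\alpha_i$ and $\Theta\circ\alpha_j$ with the same $\Theta$. For $\alpha=\alpha_j\alpha_i^{-1}$ we get
$$u\circ\Theta\circ\alpha=u\circ\Theta+(j-i).\tag{6.6}$$
So $\alpha$ has no fixed point. It is not a map $z\mapsto\lambda z$ of $\mathbb C^*$ either, by comparison of constant Laurent coefficients. Thus $\alpha$ is a translation of $\mathbb C$, and $\deg\Theta\le2$.

If $\Theta$ were quadratic, composing $\alpha$ with the involution of $\Theta$ would give a solution of (6.6) with a fixed point. So $\Theta$ is affine, and $a_j-a_i$ is constant. This proves (6.5).

By (6.3) and (6.5), $r_{v+kw}=G+c$. Composing on the right with $g^{kq}$ and cancelling $G$ gives
$$f^{kp}=g^{kq}+c.$$
Both $f$ and $g$ commute with $g^{kq}$ and with $g^{kq}+c$. Hence they commute with translation by $c$. Theorem A is proved. ∎

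**Proof of Corollary B.** By the classical results quoted in the introduction, we may assume that both functions are transcendental. Write $f^p=g^q+c$ as in Theorem A. The Fatou set of $g$ is invariant under translation by $c$, so it is forward invariant under $f^p$. By Montel's theorem it lies in the Fatou set of $f$. The reverse inclusion follows by symmetry. ∎
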